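\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\An}{An}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
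\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Coherent sheaves on non-algebraic complex tori]{Coherent sheaves on non-algebraic complex tori:\\ a Hodge-group criterion and the spin exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a simple complex torus that is not an abelian variety. We show that, with one explicit class of
exceptions, every reflexive sheaf on $X$ is locally free and is an iterated extension of projectively flat
bundles. The exceptions are of Kuga--Satake type: their Hodge group acts through $\mathrm{Spin}(3,k)$, and
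their dimension is a power of two. Outside this class, the Chern classes of coherent sheaves are generated by
the N\'eron--Severi group and the class of a point, so every other Hodge class violates the K\"ahler form of the
Hodge conjecture. A simple torus whose dimension is not a power of two has the resolution property if and only
if it is algebraic. For the tori of number fields, exceptions can occur only when the reflex field is a Salem field.

\medskip
\noindent{\scshape R\'esum\'e.} Soit $X$ un tore complexe simple non alg\'ebrique. Nous montrons que tout
faisceau r\'eflexif sur $X$ est localement libre et extension it\'er\'ee de fibr\'es projectivement plats, sauf
peut-\^etre si $X$ est de type Kuga--Satake, auquel cas sa dimension est une puissance de deux. Hors de ces
exceptions, le groupe de N\'eron--Severi et la classe d'un point engendrent les classes de Chern des faisceaux
coh\'erents.
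\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X=V/\Lambda$ be a compact complex torus of dimension $n$. Its line bundles are described by the theorem of
Appell and Humbert. Its subvarieties are described by a theorem of Ueno~\cite{Ue}: each is the preimage of a
projective variety in a quotient torus. For sheaves of higher rank there has been no comparable description.
This matters for the Hodge conjecture. On a K\"ahler manifold, subvarieties are too scarce to account for the
Hodge classes, and the natural substitutes are the Chern classes of coherent sheaves.

Our starting point is the work of Oeljeklaus~\cite{Oe} on the complex Lie groups attached to a number field.
He decides by a Galois criterion when such a group has a Riemann form, computes its N\'eron--Severi group, and
shows that a group without a Riemann form has only constant meromorphic functions. His criterion plays the
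positivity of a rational two-form against its Galois symmetry. We do the same with a rational four-form, the
second Chern class. We work with compact tori, and we assume nothing about their endomorphisms.

The known results in higher rank concern special situations. Voisin~\cite{Vo} found four-dimensional tori with
Hodge classes that are not combinations of Chern classes of coherent sheaves. She also showed that on a very
general torus of dimension at least $3$ the ideal of a point has no locally free resolution.
Verbitsky~\cite{Ve2} and Meinhardt~\cite{Me} studied the category of coherent sheaves on a very general torus.
All these arguments require that $\NS(X)=0$ and that the Hodge classes of degree $4$ be orthogonal to
$\omega^{n-2}$ for a K\"ahler class $\omega$. Every stable sheaf then satisfies equality in the Bogomolov
inequality, and is flat. Without such hypotheses the conclusion can fail. Tori of dimension $2$ may carry bundles
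with no subsheaf of intermediate rank~\cite{EF}, and they have the resolution property~\cite{Sc}.
Markman~\cite{Mk} constructed sheaves with nonzero second Chern class on a family of four-dimensional tori
whose very general member has $\NS=0$.

Which tori carry sheaves that are not built from line bundles? We show that a simple torus of this kind is either
an abelian variety or belongs to one class, which contains the two-dimensional tori and those of Markman
(Theorem~\ref{thm:main}). We call the tori of this class \emph{of spin type}. They are modelled on the
Kuga--Satake tori of non-projective K3 surfaces, and their dimension is a power of two. On every other simple
torus, all reflexive sheaves are iterated extensions of projectively flat bundles. So in all dimensions that
are not powers of two, we determine exactly which Hodge classes of a simple non-algebraic torus come from coherent
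sheaves, and which simple tori have the resolution property.

Here is the idea. Choose a flat metric adapted to the Hodge group of $X$, and a Hermite--Einstein connection on a
stable sheaf. The Hodge group fixes the second Chern class. Since this class computes the energy of the
connection, its symmetries force components of the curvature to vanish. For the compact symmetries this is the
mechanism of Verbitsky's hyperholomorphic bundles~\cite{Ve1} and of Mu\~noz's spin rotations~\cite{Mu}; we use the
noncompact ones as well. On the other hand, we prove that on a simple torus a nonzero curvature never splits along
a decomposition of $V$. The two facts together impose Clifford relations on the Lie algebra of the Hodge group.
Complex conjugation then acts on a Cartan subalgebra as minus a reflection, and its Galois conjugates force the
weights to be the vertices of a cube. Clifford modules appear in a related way in the work of Soldatenkov and
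Verbitsky on tori inside hyperk\"ahler manifolds~\cite{SV}; see also~\cite{KSV}.

The analysis occupies Sections~\ref{sec:classes} and~\ref{sec:rigidity}, and the group theory
Section~\ref{sec:weights}. They are combined in Section~\ref{sec:proof}. Section~\ref{sec:general} treats tori
that are not simple. Section~\ref{sec:consequences} deals with resolutions and with the tori of number fields.
The examples of Section~\ref{sec:examples} include a strongly positive Hodge class that does not come from
coherent sheaves. We do not decide whether \emph{every} torus of spin type is a true exception; see
Remark~\ref{rem:exceptions}.

\section{Setting and statements}\label{sec:setting}

\subsection{Tori and sheaves}
We regard $V=\Lambda\otimes\R$ as a real vector space with a complex structure $J$, and we identify $H^*(X,\R)$
with the space of constant forms. A nonzero torus is \emph{simple} if it has no subtori other than $0$ and itself.
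Multiplication by an integer $m$ is written $[m]$. All sheaves are coherent.

We use Ueno's theorem in the following form~\cite[\S10]{Ue}. If $W\subseteq X$ is an irreducible subvariety and $Y$
is the identity component of its stabilizer, then $W/Y$ lies in a translate of an abelian subvariety of $X/Y$. Thus,
if no nonzero subquotient of $X$ is algebraic, every irreducible subvariety is a translate of a subtorus. On a
simple non-algebraic torus, every proper analytic subset is finite.

A bundle $P$ of rank $r$ is \emph{projectively flat} if $\mathbb P(P)$ is defined by a homomorphism
$\Lambda\to\mathrm{PU}(r)$. Commutators of lifts to $\mathrm U(r)$ are $r$-th roots of unity, so this homomorphism
lifts to $\mathrm U(r)$ on $r\Lambda$. Hence $[r]^*P$ is a direct sum of line bundles.

\begin{definition}
A simple torus is \emph{elementary} if it is not algebraic, has dimension at least $3$, and every reflexive sheaf
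on it is locally free and has a filtration by subbundles with projectively flat quotients.
\end{definition}

Let $\An(X)\subseteq H^*(X,\Q)$ be the span of the homogeneous components of the Chern characters of all sheaves.
It is a ring of Hodge classes, and it contains all Chern classes of sheaves and all classes of subvarieties. The
K\"ahler form of the Hodge conjecture asks whether it contains every Hodge class~\cite{Vo}. We write $\Q[\NS(X)]$
for the unital subalgebra generated by the N\'eron--Severi group.

\subsection{The Hodge group}\label{subsec:hodge}
The \emph{Hodge group} $G$ is the smallest algebraic $\Q$-subgroup of $\mathrm{GL}(\Lambda_\Q)$ whose real points
contain the circle $\{e^{tJ}\}$. It is connected and lies in $\mathrm{SL}(\Lambda_\Q)$. The Hodge classes are the
rational $G$-invariant forms, and the subtori correspond to the $G$-stable subspaces of $\Lambda_\Q$. Let
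$\fg\subseteq\End(V)$ be the Lie algebra of $G(\R)$.

\begin{definition}
A simple torus is \emph{of spin type} if there are real quadratic spaces $T_1,\dots,T_s$ of equal dimension and an
isomorphism $\fg\cong\bigoplus_v\so(T_v)$ such that
\begin{enumerate}[(i),leftmargin=0.9cm]
\item the orthogonal sum of the $T_v$ has signature $(3,k)$ for some $k\ge0$;
\item each $\so(T_v)$ acts on $V\otimes\C$ by a sum of spin or half-spin representations;
\item $J$ is an infinitesimal rotation of a positive definite plane in one of the $T_v$.
\end{enumerate}
\end{definition}

This is how the Hodge group acts in the Kuga--Satake construction for a Hodge structure of K3 type and signature
$(3,k)$. Several summands occur when that Hodge structure has real or Salem multiplication~\cite{BGS}.

\begin{theorem}[trichotomy]\label{thm:main}
Let $X$ be a simple complex torus of dimension $n$. Then one of the following holds.
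\begin{enumerate}[(a),leftmargin=0.9cm]
\item $X$ is an abelian variety.
\item $X$ is of spin type, and $n$ is a power of two.
\item $X$ is elementary.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:general}
Let $X$ be a complex torus all of whose simple subquotients are elementary.
\begin{enumerate}[(a),leftmargin=0.9cm]
\item For every reflexive sheaf $E\ne0$ there are an integer $m\ge1$, a line bundle $L$ and an injection
$L\to[m]^*E$.
\item $\An(X)=\sum_Y i_{Y*}\,\Q[\NS(Y)]$, where $i_Y\colon Y\to X$ runs through all subtori, including $0$ and $X$.
\end{enumerate}
\end{theorem}

Recall that $X$ has the \emph{resolution property} if every sheaf on it is a quotient of a vector bundle.

\begin{corollary}\label{cor:main}
Let $X$ be a simple torus whose dimension $n$ is not a power of two. The following are equivalent.
\begin{enumerate}[(a),leftmargin=0.9cm]
\item $X$ is an abelian variety.
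\item $X$ has the resolution property.
\item Some reflexive sheaf on $X$ is not locally free.
\end{enumerate}
If they fail, then $\An(X)=\Q[\NS(X)]+H^{2n}(X,\Q)$. In that case the K\"ahler form of the Hodge conjecture holds on
$X$ if and only if every Hodge class of degree less than $2n$ is a polynomial in classes of line bundles.
\end{corollary}

\subsection{Number fields}
Let $K$ be a totally imaginary number field, let $\Sigma=\Hom(K,\C)$, and let $S\subseteq\Sigma$ contain one
embedding from each place. As in~\cite{Oe}, put $A_S=\C^S/\cO_K$. The \emph{reflex field} $K^*$ is the fixed field
of the stabilizer of $S$ in the absolute Galois group of $\Q$. A \emph{Salem field} is a quadratic extension of a
totally real field that has degree at least $4$ over $\Q$ and exactly two real embeddings.

\begin{theorem}[reflex criterion]\label{thm:reflex}
If $K^*$ is neither a CM field nor a Salem field, then $A_S$ is isogenous to a power of an elementary torus. In
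particular Theorem~\ref{thm:general} applies to $A_S$.
\end{theorem}

\section{Stable sheaves and Hodge classes of degree four}\label{sec:classes}

In Sections~\ref{sec:classes}--\ref{sec:proof} the torus $X$ is simple. Then $\Lambda_\Q$ is an irreducible
$G$-module, so $G$ is reductive. By a theorem of Mostow~\cite{Mo}, $V$ has an inner product for which $G(\R)$ is
stable under transposition. The orthogonal elements form a maximal compact subgroup, and every compact subgroup is
conjugate into it. So we may assume that $J$ is orthogonal. We fix such an inner product, and let
$\omega=\langle J\cdot,\cdot\rangle$ be its K\"ahler form. Stability always refers to $\omega$.

Write $\fg=\fk\oplus\fp$, with $\fk$ skew and $\fp$ symmetric; thus $J\in\fk$. Put $\cK=\exp\fk$ and
\[
  \fp_J=\{A\in\fp:\ AJ=JA\}.
\]
Let $\fa\subseteq\End(V)$ be the associative algebra generated by the $\cK$-conjugates of $J$. The
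\emph{Clifford conditions} are the following.
\begin{enumerate}[(C1),leftmargin=1.2cm]
\item $\fa$ is isomorphic to $\C$ or to the quaternions $\HH$.
\item The square of every element of $\fp_J$ is a scalar.
\item If $\fa\cong\HH$, no nonzero element of $\fp$ commutes with $\fa$.
\end{enumerate}

Until the end of Section~\ref{sec:rigidity} we assume that $X$ is not algebraic, that $n\ge3$, and that $E$ is a
stable reflexive sheaf of rank $r$. It is locally free outside a finite set $Z$; put $X^\circ=X\setminus Z$. By the
theorem of Bando and Siu~\cite[Thm.~3]{BS}, $E|_{X^\circ}$ has a Hermite--Einstein metric with square integrable
curvature. This metric solves an elliptic system with analytic coefficients, so it is real analytic~\cite{Mor}.

Let $F$ be the trace-free part of the curvature. It is a primitive $(1,1)$-form with skew-Hermitian values. The
induced connection $\nabla$ on $\End E$ has curvature $\ad F$, and $F$ satisfies the Bianchi identity. We identify
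vectors of $V$ with constant vector fields. The $L^2$-norm $\|\cdot\|$ is taken with total volume $1$.

For a real two-form $\alpha$ on $V$ define $q(\alpha)$ by
$\alpha\wedge\alpha\wedge\omega^{n-2}/(n-2)!=-q(\alpha)\vol$. The Hodge--Riemann relations give
\begin{equation}\label{eq:HR}
  q(\alpha)\le|\alpha|^2,\quad\text{with equality if and only if $\alpha$ is primitive of type $(1,1)$.}
\end{equation}

\begin{lemma}\label{lem:class}
Let $H$ be a parallel complex subbundle of $\End E|_{X^\circ}$, with curvature $R$, and let
$\delta_H\in\bigwedge^4V^*$ be the mean value of $\tr(R\wedge R)$. Then $\delta_H/8\pi^2$ is a Hodge class. If
$\delta_H=0$, then $R=0$.
\end{lemma}

\begin{proof}
The form $\gamma=\tr(R\wedge R)$ is closed, integrable and of type $(2,2)$. Its class is $-8\pi^2\ch_2(H)$. It lies in
$H^4(X^\circ,\R)$, which equals $H^4(X,\R)$ because $n\ge3$. We must show that this class is the mean value of
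$\gamma$.

Let $\Theta$ be a constant form of degree $2n-4$. Near $Z$ write $\Theta=d\eta$ with $|\eta|=O(\operatorname{dist}(\cdot,Z))$.
Let $\chi_\epsilon$ be $1$ within distance $\epsilon$ of $Z$ and $0$ beyond distance $2\epsilon$, with
$|d\chi_\epsilon|=O(1/\epsilon)$. The closed forms $\Theta_\epsilon=\Theta-d(\chi_\epsilon\eta)$ have compact support
in $X^\circ$, so $\int\gamma\wedge\Theta_\epsilon=[\gamma]\cdot[\Theta]$. They are uniformly bounded and tend to
$\Theta$ pointwise on $X^\circ$. By dominated convergence, $\int\gamma\wedge\Theta=[\gamma]\cdot[\Theta]$, as required.

Locally $R=\sum_j\alpha_j\xi_j$, with real primitive $(1,1)$-forms $\alpha_j$ and skew-Hermitian endomorphisms
$\xi_j$ that are orthonormal for $-\tr(\xi\xi')$. Then $\gamma=-\sum_j\alpha_j\wedge\alpha_j$, and~\eqref{eq:HR} gives
$\delta_H\wedge\omega^{n-2}/(n-2)!=\|R\|^2\vol$.
\end{proof}

Let $\delta$ be the mean value of $\tr(F\wedge F)$. Since $\delta_{\End E}=2r\delta$, the lemma shows that
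\emph{$\delta$ is invariant under $G(\R)$.}

\section{Rigidity of the curvature}\label{sec:rigidity}

\begin{lemma}\label{lem:parallel}
If $\nabla F=0$, then $F=0$.
\end{lemma}

\begin{proof}
For $u,v\in V$ the endomorphism $F(u,v)$ is parallel, hence holomorphic on $X^\circ$. It extends to $X$ because $E$ is
reflexive. It is a scalar because $E$ is stable, and its trace is zero.
\end{proof}

The next lemma is false on products of tori. Simplicity enters through the Chern class of an auxiliary bundle.

\begin{lemma}[splitting lemma]\label{lem:splitting}
Let $V=V_1\oplus V_2$ with nonzero real subspaces $V_1,V_2$. If $F(V_1,V_2)=0$ on $X^\circ$, then $F=0$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the space of real analytic sections $s$ of $\End E$ over $X^\circ$ with $\nabla_vs=0$ for all
$v\in V_2$. By the Bianchi identity it contains $F(u,u')$ for all $u,u'\in V_1$. The operators $\nabla_u$ and
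$\nabla_v$ commute for $u\in V_1$ and $v\in V_2$, because $F(u,v)=0$. So $\mathcal S$ is stable under $\nabla_w$ for
every $w\in V$.

Let $H_1(x)$ be the span of the values at $x$ of the sections in $\mathcal S$. Take $s\in\mathcal S$ and a segment
$t\mapsto x+tw$ in $X^\circ$, and transport $s(x+tw)$ back to $x$. This gives an analytic curve whose derivatives at
$t=0$ are the vectors $\nabla_w^ks(x)\in H_1(x)$. So the curve stays in $H_1(x)$. Hence parallel transport along
segments identifies the spaces $H_1(x)$, and they form a parallel subbundle $H_1$.

For $v,v'\in V_2$ and $s\in\mathcal S$ we have $[F(v,v'),s]=[\nabla_v,\nabla_{v'}]s=0$. Thus the curvature of $H_1$
vanishes when contracted with any $v\in V_2$, and so does $\delta_{H_1}$. By Lemma~\ref{lem:class}, the kernel
$\{v:\iota_v\delta_{H_1}=0\}$ is defined over $\Q$ and stable under $G$. It contains $V_2$ and $X$ is simple, so it is
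all of $V$. Hence $\delta_{H_1}=0$, and $H_1$ is flat. Exchanging $V_1$ and $V_2$ gives a second flat parallel
subbundle $H_2$.

The form $F$ takes its values in the flat unitary bundle $H_1+H_2$. It is closed, and it is coclosed because
$*F=-F\wedge\omega^{n-2}/(n-2)!$. Its coefficients in parallel frames are therefore harmonic functions. Such frames
exist on punctured balls around the points of $Z$. A square integrable harmonic function on a punctured ball of real
dimension at least $4$ extends across the centre. So $|F|^2$ is smooth on $X$, with Laplacian $2|\nabla F|^2$.
Integration over $X$ gives $\nabla F=0$, and Lemma~\ref{lem:parallel} applies.
\end{proof}

\begin{proposition}\label{prop:clifford}
If $F\ne0$, then the Clifford conditions hold.
\end{proposition}

\begin{proof}
Write locally $F=\sum_j\alpha_j\xi_j$, as in the proof of Lemma~\ref{lem:class}.

\smallskip\noindent\emph{Step 1: condition (C1).} Let $g\in\cK$. Since $g^*\delta=\delta$ and $g$ is orthogonal,
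\[
  \int\sum_jq(g^*\alpha_j)=\int\sum_jq(\alpha_j)=\int\sum_j|\alpha_j|^2=\int\sum_j|g^*\alpha_j|^2 .
\]
By~\eqref{eq:HR}, every $g^*\alpha_j$ has type $(1,1)$. So $\alpha_j$ has type $(1,1)$ for the complex structure
$gJg^{-1}$. Regard the values of the $\alpha_j$, at all points, as skew endomorphisms of $V$, and let $\fb$ be their
commutant. We have shown that $\fa\subseteq\fb$.

The algebra $\fb$ is stable under transposition. If it contained a symmetric element that is not a scalar, an
eigenspace and its orthogonal complement would contradict Lemma~\ref{lem:splitting}. So $b^{\mathsf T}b$ is a
positive scalar for every nonzero $b\in\fb$. Hence $\fb$ is a division algebra, and so is $\fa$. Since $J\in\fa$, this
gives (C1). We also see that every $I\in\fa$ with $I^2=-1$ is orthogonal and satisfies $F(Iu,v)=-F(u,Iv)$.

\smallskip\noindent\emph{Step 2: condition (C2).} Let $A\in\fp_J$. Choose a unitary basis $e_1,\dots,e_n$ of $(V,J)$
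with $Ae_k=a_ke_k$ and $a_k\in\R$. Put
\[
  f_k=F(e_k,Je_k),\qquad \nu_{kl}=\|F(e_k,e_l)\|^2+\|F(e_k,Je_l)\|^2 .
\]
Primitivity says that $\sum_kf_k=0$. Since $F$ has type $(1,1)$, expanding the wedge product gives
\[
  \delta(e_k,Je_k,e_l,Je_l)=2\bigl(\nu_{kl}-\langle f_k,f_l\rangle\bigr),
\]
with the $L^2$ inner product on the right. Pulling $\delta$ back by $e^{tA}$ multiplies this number by
$e^{2t(a_k+a_l)}$. As $\delta$ is invariant,
\begin{equation}\label{eq:weights}
  \nu_{kl}=\langle f_k,f_l\rangle\qquad\text{whenever } a_k+a_l\ne0 .
\end{equation}
Let $P=\{k:|a_k|=|a_1|\}$ and $f=\sum_{k\in P}f_k$. Summing~\eqref{eq:weights} over $k\in P$ and $l\notin P$ gives
\[
  0\le\sum_{k\in P,\ l\notin P}\nu_{kl}=\langle f,-f\rangle\le0 .
\]
So $F$ splits along the complex spans of $\{e_k:k\in P\}$ and $\{e_l:l\notin P\}$. By Lemma~\ref{lem:splitting} the
second span is zero, and $A^2=a_1^2$.

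\smallskip\noindent\emph{Step 3: condition (C3).} Suppose that $\fa\cong\HH$ and that $A\in\fp$ is nonzero and commutes
with $\fa$. By Step~2 we may assume $A^2=1$. The eigenspaces $V_+$ and $V_-$ of $A$ are stable under $\fa$. Choose
$I\in\fa$ with $I^2=-1$ and $IJ=-JI$. Then $V_+$ has a unitary basis made of pairs $e,Ie$, and
$F(Ie,JIe)=-F(e,Je)$. So the $f_k$ belonging to this basis have sum zero. Summing~\eqref{eq:weights} over all $k,l$
of this basis gives $F(V_+,V_+)=0$. In the same way $F(V_-,V_-)=0$.

For $u,u'\in V_+$ and $y\in V_-$ put $B(u,u',y)=\nabla_uF(u',y)$. By the Bianchi identity, $B$ is symmetric in $u$
and $u'$. So each of $I$ and $J$ can be moved from either of the first two arguments to the third, with a change of
sign. Doing this in the two possible orders, we get
\[
  B(u,u',JIy)=B(Iu,Ju',y)=B(u,u',IJy).
\]
Since $JI=-IJ$, it follows that $B=0$. The same holds with $V_+$ and $V_-$ exchanged. Hence $\nabla F=0$, which
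contradicts Lemma~\ref{lem:parallel}.
\end{proof}

\section{The weights of the Hodge group}\label{sec:weights}

Sheaves play no role in this section. We prove the following statement, in any dimension.

\begin{proposition}\label{prop:spin}
A simple non-algebraic torus that satisfies the Clifford conditions is of spin type, and its dimension is a power of
two.
\end{proposition}

Let $X$ be such a torus. Since $\Lambda_\Q$ is irreducible, the irreducible constituents of $V\otimes\C$ are Galois
conjugate. They have a common dimension $f$ and a common multiplicity $m$, and
\begin{equation}\label{eq:schur}
  m\ \text{divides}\ f .
\end{equation}
Indeed, the algebra generated by $G(\Q)$ is a matrix algebra $M_l(D)$ over a division algebra $D$. The degree of $D$
over its centre is $m$, and $f=lm$.

\begin{lemma}\label{lem:compact}
If $\fp_J=0$, then $\fa\cong\HH$ and the conclusion of Proposition~\ref{prop:spin} holds.
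\end{lemma}

\begin{proof}
Conjugation by $J$ is an involution of $\fp$ without nonzero fixed vectors. So $\fp$ anticommutes with $J$, and hence
with every $\cK$-conjugate of $J$.

Suppose $\fa\cong\C$. Then $J$ commutes with the connected group $\cK$, and it follows that $\omega$ is
$G$-invariant. The space of invariant two-forms is defined over $\Q$. A rational invariant form close to $\omega$
is a polarization, contrary to our assumption.

So $\fa\cong\HH$. The span $\mathfrak s$ of the $\cK$-conjugates of $J$ is an ideal of $\fk$ that generates $\fa$. It
is therefore the algebra $\so(3)$ of imaginary quaternions. Now $\fp$ anticommutes with $I$, $J$ and $IJ$, where $I$
is as in Section~\ref{sec:rigidity}. Hence $\fp=0$.

The Galois conjugates of $\mathfrak s\otimes\C$ are simple ideals of $\fg\otimes\C$. Their sum is defined over $\Q$
and contains $J$, so it is everything. Thus $\fg\cong\so(3)^s$, and each factor acts on $V\otimes\C$ by a multiple of
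its two-dimensional representation. We take $T_1$ positive definite and the other $T_v$ negative definite. Finally
$f=2^s$ and $2n=mf$, which is a power of two by~\eqref{eq:schur}.
\end{proof}

From now on $\fp_J\ne0$. Fix $A\in\fp_J$ with $A^2=1$. Commuting elements of $\fp_J$ are proportional: by (C2) applied
to both and to their sum, their product is a scalar. Let $\ft_0$ be a maximal abelian subalgebra of the centralizer
of $A$ in $\fk$, with $J\in\ft_0$. Then $\ft=\R A\oplus\ft_0$ is its own centralizer in $\fg$, so it is a Cartan
subalgebra. The real span of its cocharacters is
\[
  U=\R A\oplus\iu\,\ft_0 ,
\]
and the trace form of $V$ is positive definite on $U$. Put $\mu=-\iu J\in U$. Let $\Omega\subseteq U^*$ be the set of
weights of $V\otimes\C$. It spans $U^*$, and both $A$ and $\mu$ take only the values $\pm1$ on it.

Consider the semilinear maps $\operatorname{Ad}(g)\circ\sigma$, with $g\in G(\C)$ and $\sigma\in\operatorname{Aut}(\C)$,
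that preserve $\ft\otimes\C$. They act on the lattice of cocharacters, and so define a finite group $\cW$ of
isometries of $U$. This group contains the Weyl group and permutes the weights and the roots. It also contains
complex conjugation $c$, which fixes $A$ and is $-1$ on $\iu\,\ft_0$. So \emph{$-c$ is the reflection in $A$.}

The orbit $\cW\mu$ spans $U$. Indeed, its span is rational and stable under the Weyl group, so it is the Cartan
subspace of a connected normal subgroup of $G_\C$. This subgroup is stable under $\operatorname{Aut}(\C)$, hence defined
over $\Q$. It contains the circle $\{e^{tJ}\}$, so it is $G_\C$.

\begin{lemma}[cube lemma]\label{lem:cube}
There is an orthogonal basis $A_1=A$, $A_2=\mu,\ A_3,\dots,A_d$ of $U$ with $\cW\mu=\{\pm A_1,\dots,\pm A_d\}$. In the
dual coordinates, $\Omega$ is a subset of $\{\pm1\}^d$ with $2^d$ or $2^{d-1}$ elements.
\end{lemma}

\begin{proof}
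Let $A_1=A,A_2,\dots,A_d$ represent the orbit $\cW A$ up to sign. Each $A_i$ takes the values $\pm1$ on $\Omega$. Let
$s_i$ be the reflection in $A_i$. Then $-s_i$ is a conjugate of $c$, so $-s_i$ and $s_is_j$ lie in $\cW$.

For $i\ne j$ we have $s_jA_i=A_i-tA_j$ with $|t|<2$, because $A_i$ and $A_j$ have equal length and are not
proportional. The three vectors $s_jA_i$, $A_i$, $A_j$ take values $\pm1$ at any weight. So $t$ is an even integer, and
$t=0$. Thus the $A_i$ are orthogonal.

The vector $\mu$ is orthogonal to $A_1$. It is not orthogonal to all the $A_i$, since its orbit spans $U$. Say
$\langle\mu,A_2\rangle\ne0$. Then $s_2\mu=s_2s_1\mu$ lies in $\cW\mu$, so it takes the values $\pm1$ on $\Omega$. The
difference $\mu-s_2\mu$ is a nonzero multiple of $A_2$, so it vanishes at no weight. Hence $s_2\mu=-\mu$, and we may
take $A_2=\mu$. As $c\mu=-\mu$, the orbit of $\mu$ is as stated, and the $A_i$ form a basis. Finally, $\Omega$ is
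stable under the $s_is_j$, that is, under all even changes of sign.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spin}]
\emph{Step 1: the dimension.} All weights have the same length. So the weights of an irreducible constituent form a
single Weyl orbit and have multiplicity one, and non-isomorphic constituents have no weight in common. Therefore
$f$ divides $|\Omega|$, and $2n=m|\Omega|$. By~\eqref{eq:schur} and Lemma~\ref{lem:cube}, $n$ is a power of two.

\smallskip\noindent\emph{Step 2: the complex Lie algebra.} Let $\varepsilon_1,\dots,\varepsilon_d$ be the dual basis.
Since the weights lie on a sphere, a string of weights has at most two members. So each root $\alpha$ equals
$\lambda-s_\alpha\lambda$ for some weight $\lambda$. The reflection $s_\alpha$ permutes the $\pm A_i$. Hence $\alpha$
has the form $\pm2\varepsilon_i$ or $\pm2\varepsilon_i\pm2\varepsilon_j$. The set of roots is stable under $-1$ and the
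$-s_i$, hence under all changes of sign.

Call $i$ and $j$ equivalent if $i=j$ or $2\varepsilon_i+2\varepsilon_j$ is a root. Root reflections show that this is
an equivalence relation. As $\cW$ is transitive on the lines $\R A_i$, the classes have a common size $h$, and either
all or none of the $2\varepsilon_i$ are roots. So $\fg\otimes\C$ is a sum of copies of $\so(N,\C)$, one for each class,
with $N=2h+1$ or $N=2h$. Their vector representations have the nonzero weights $\pm2\varepsilon_i$. On $V\otimes\C$
they act with spin weights.

\smallskip\noindent\emph{Step 3: the real form.} Complex conjugation and transposition preserve each line $\R A_i$.
So $\fg=\bigoplus_v\fg_v$, where each $\fg_v$ is stable under transposition and has a self-conjugate vector
representation. Thus $\fg_v$ is $\so(T_v)$ for a real quadratic space $T_v$, or the quaternionic form $\so^*(2h)$ with
$h\ge2$. Let $\fg_{v_1}$ contain $A$, and let $\fg_{v_2}$ contain $J$.

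For $v\ne v_1,v_2$ the space $\fp\cap\fg_v$ lies in $\fp_J$ and commutes with $A$, so it is zero. Then $\fg_v$ is
compact, and we take $T_v$ negative definite. The algebra $\fg_{v_1}$ is not quaternionic, because $A$ has a simple
real eigenvalue in its vector representation.

By (C1), a $\cK$-conjugate of $J$ that commutes with $J$ is $\pm J$. This excludes $\fg_{v_2}=\so^*(2h)$, where the Weyl
group of the maximal compact subalgebra $\mathfrak u(h)$ would move $A_2$ to some other $\pm A_j$. So
$\fg_{v_2}=\so(T_{v_2})$, and $J\in\fk$ rotates a definite plane. Choose the sign of the quadratic form so that this
plane is positive, and let $(p,p')$ be the signature of $T_{v_2}$. If $p\ge4$, a $\cK$-conjugate of $J$ rotates an
orthogonal plane, which is again excluded. So $p$ is $2$ or $3$.

If $v_1=v_2$, then $A$ acts on the orthogonal complement of the plane with a nonzero real eigenvalue. This complement
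is then indefinite, so $p=3$. If $v_1\ne v_2$, then $\fp\cap\fg_{v_1}\subseteq\fp_J$. So $\fg_{v_1}$ has real rank one,
and we give $T_{v_1}$ the signature $(1,N-1)$. Here $p=3$ would give $\fa\cong\HH$ commuting with $A$, contrary to
(C3); so $p=2$. In both cases the sum of the $T_v$ has signature $(3,k)$.
\end{proof}

\section{Proof of the trichotomy}\label{sec:proof}

Let $X$ be simple and not algebraic, so that $n\ge2$. By Proposition~\ref{prop:spin} it suffices to show that $X$
satisfies the Clifford conditions or is elementary.

If $n=2$, the conditions hold. The orthogonal complex structures on $\R^4$ that induce a given orientation lie in one
quaternion algebra, which gives (C1). A Hermitian $2\times2$ matrix of trace zero has scalar square, which gives (C2).
A symmetric endomorphism of $\R^4$ that commutes with $\HH$ is a scalar, and it is zero if its trace is. This gives (C3).

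Now let $n\ge3$, and suppose that the Clifford conditions fail. Let $E$ be a stable reflexive sheaf. By
Proposition~\ref{prop:clifford} we have $F=0$, so $\mathbb P(E|_{X^\circ})$ is defined by a homomorphism from
$\pi_1(X^\circ)=\Lambda$ to $\mathrm{PU}(r)$. On a small punctured ball around a point of $Z$, the bundle $E$ is then a
sum of copies of one line bundle. That line bundle is trivial, since $n\ge3$. As $E$ is reflexive, it is locally free,
and by Hartogs' theorem it is projectively flat on $X$.

We pass to arbitrary reflexive sheaves by a depth argument, as in~\cite{Me} for very general tori. On $X$, a sheaf is
locally free outside a finite set, so it is reflexive exactly when its depth is at least $2$ at every point of its
support. Consequently:
\begin{equation}\label{eq:depth}
  \text{the quotient of a reflexive sheaf by a locally free subsheaf is reflexive.}
\end{equation}
Indeed, its depth is at least $\min(2,n-1)=2$.

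Let $E\ne0$ be reflexive. It contains a saturated stable subsheaf $P\ne0$, which is reflexive and hence a projectively
flat bundle. By~\eqref{eq:depth} and induction on the rank, $E/P$ is locally free and is filtered as required. So the
same holds for $E$, and $X$ is elementary. \qed

\begin{lemma}\label{lem:rank}
On an elementary torus every morphism of vector bundles has constant rank. In particular, a nonzero section of a
vector bundle vanishes nowhere.
\end{lemma}

\begin{proof}
The kernel is reflexive, hence locally free. By~\eqref{eq:depth} the image is locally free, and then so is the cokernel.
\end{proof}

\section{Tori that are not simple}\label{sec:general}

\begin{proof}[Proof of Theorem~\ref{thm:general}(a)]
We use induction on $\dim X$, the case $X=0$ being clear. We may replace $E$ by $[m]^*E$ at any time. Let
$Y\subseteq X$ be a simple subtorus, $\widehat Y=\Pic^0(Y)$ its dual, and $\pi\colon X\to X/Y$ the projection. For
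$x\in X$ let $E_x$ be the pull-back of $E$ under the map $Y\to X$, $y\mapsto x+y$. Thus $E_{x+y}=t_y^*E_x$. We call
$x$ \emph{general} if $\pi(x)$ lies in a suitable dense Zariski open set. We use generic flatness and Grauert's
base change theorem~\cite{BaS} without further mention.

For general $x$ the sheaf $E_x$ is the dual of $(E^\vee)_x$. So it is reflexive, and hence filtered by projectively flat
bundles. After replacing $E$ by $[r!]^*E$, where $r$ is the rank, we may assume that it is filtered by line bundles.

\smallskip\noindent\emph{Step 1: a family of line subbundles.} For a line bundle $L$ on $Y$ put
\[
  W_L=\bigl\{(x,\alpha)\in X\times\widehat Y:\ H^{\dim Y}\bigl(Y,(E^\vee)_x\otimes L\otimes\alpha\bigr)\ne0\bigr\}.
\]
This set is analytic: it is the support of a direct image of top degree, and these commute with base change. By Serre
duality, the condition for general $x$ is $\Hom(L\otimes\alpha,E_x)\ne0$. Since $\NS(Y)$ is countable, some $W_L$
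projects onto $X$. Its general fibre is finite, because a nonzero map between line bundles on $Y$ is an isomorphism. It
is invariant under the translations by $(y,\varphi_L(y))$, where $\varphi_L(y)=t_y^*L\otimes L^{-1}$.

No nonzero subquotient of $X\times\widehat Y$ is algebraic. By Ueno's theorem, a component of $W_L$ that projects onto
$X$ is a translate of a subtorus. This subtorus maps to $X$ by an isogeny and contains the graph of $\varphi_L$. So
there are $m\ge1$, $\alpha_0\in\widehat Y$ and a homomorphism $\psi\colon X\to\widehat Y$ with $\psi|_Y=m\varphi_L$ and
$(mx,\alpha_0\otimes\psi(x))\in W_L$ for all $x$. The line bundles $M_x=[m]^*(L\otimes\alpha_0\otimes\psi(x))$ are the
restrictions of a line bundle $\mathcal M$ on $X\times Y$. Replacing $E$ by $[m]^*E$, we obtain
\[
  M_{x+y}\cong t_y^*M_x\quad\text{for all }x,y,\qquad \Hom(M_x,E_x)\ne0\quad\text{for general }x .
\]

\smallskip\noindent\emph{Step 2: a line bundle on $X$.} Let $a,p\colon X\times Y\to X$ be the addition and the first
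projection. The sheaf $\mathcal R=p_*(\mathcal M^{-1}\otimes a^*E)$ has rank $s\ge1$. Evaluation along $X\times\{0\}$
gives a map $\mathcal R\otimes\mathcal M|_{X\times\{0\}}\to E$; let $E'$ be its image. For general $x$ the map
$\Hom(M_x,E_x)\otimes M_x\to E_x$ is the inclusion of a subbundle, by Lemma~\ref{lem:rank}. This subbundle is $E'_x$,
because $M_{x+y}\cong t_y^*M_x$. So the line bundle $D=\det E'$ satisfies $D_x\cong M_x^{\otimes s}$.

The class of $[s]^*D$ is divisible by $s$, so $[s]^*D$ has an $s$-th root $\mathcal L$. Then $\mathcal L_x$ and
$[s]^*M_{sx}$ differ by an $s$-torsion point of $\widehat Y$, which is constant by continuity. The restriction
$\Pic^0(X)\to\widehat Y$ is onto, so after twisting $\mathcal L$ we may assume that they agree. Hence
$\Hom(\mathcal L_x,([s]^*E)_x)\ne0$ for general $x$.

\smallskip\noindent\emph{Step 3: conclusion.} Put $E''=\mathcal L^{-1}\otimes[s]^*E$. The sheaf $\pi_*E''$ is nonzero
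by Step~2, and reflexive because $\pi$ is equidimensional. By induction some $[m']^*\pi_*E''$ contains a line bundle
$L'$. The map $\pi^*\pi_*E''\to E''$ is injective on general fibres. So $\pi^*L'$ injects into $[m']^*E''$, and
$\pi^*L'\otimes[m']^*\mathcal L$ injects into $[m's]^*E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}(b)]
Let $\mathcal A$ be the right-hand side. It is a graded subspace, so each $[m]^*$ maps it bijectively to itself. For a
subtorus $Y$ the normal bundle is trivial, so $\ch(i_{Y*}E)=i_{Y*}\ch(E)$ by the Riemann--Roch theorem for
embeddings~\cite{AH}. Chern characters of line bundles span $\Q[\NS(Y)]$. Hence $\mathcal A\subseteq\An(X)$.

We prove $\ch(E)\in\mathcal A$ by induction on $\dim X$, and then on the rank of $E$. A torsion sheaf is filtered by
sheaves on reduced irreducible proper subvarieties. These are translates of subtori, and the first induction applies.
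A sheaf of positive rank differs from its double dual by torsion sheaves, so we may assume it reflexive. By (a), some
$[m]^*E$ is then an extension of a sheaf of smaller rank by a line bundle.
\end{proof}

\section{Consequences}\label{sec:consequences}

\subsection{Resolutions}
\begin{proof}[Proof of Corollary~\ref{cor:main}]
Here $n\ge3$. A projective manifold has the resolution property, and a second syzygy of the structure sheaf of a point
is reflexive of depth $2<n$ at that point. So (a) implies (b) and (c). If (a) fails, $X$ is elementary by
Theorem~\ref{thm:main}, and (c) fails. A surjection from a vector bundle onto the ideal of a point would contradict
Lemma~\ref{lem:rank}, so (b) fails too. The formula for $\An(X)$ is Theorem~\ref{thm:general}(b).
\end{proof}

The same argument shows that no torus with an elementary subtorus has the resolution property: restrict the surjection
to the subtorus.

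\subsection{The tori of number fields}
\begin{proof}[Proof of Theorem~\ref{thm:reflex}]
The complex structure of $A_S$ lies in $K\otimes\R$, so the Hodge group is an algebraic torus inside $K^\times$. The
Hodge structure $K$ is therefore semisimple. It is isotypic, because its isotypic components are $K$-subspaces. So $A_S$
is isogenous to a power of a simple torus $B$ with the same Hodge group. In $K\otimes\C=\C^\Sigma$ the cocharacter $\mu$
is the function equal to $1$ on $S$ and $-1$ elsewhere. Its Galois orbit is thus $\Hom(K^*,\C)$.

If $B$ is algebraic, then $K^*$ is a CM field by the theory of Shimura and Taniyama; see~\cite[\S11]{Oe} for the
reduction to a CM type. Suppose that $B$ is neither algebraic nor elementary. By Section~\ref{sec:proof} it satisfies
the Clifford conditions. Since $G$ is commutative, $\fa\cong\C$, and so $\fp_J\ne0$ by Lemma~\ref{lem:compact}. The Weyl
group is trivial. By Lemma~\ref{lem:cube} the Galois orbit of $\mu$ is $\{\pm A_1,\dots,\pm A_d\}$ with $d\ge2$. Complex
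conjugation fixes $\pm A_1$ and interchanges $A_i$ and $-A_i$ for $i\ge2$. So $K^*$ has exactly two real embeddings, and
the pairs $\{\pm A_i\}$ are the embeddings of a totally real subfield of index two. Thus $K^*$ is a Salem field.
\end{proof}

When $A_S$ is algebraic, it has complex multiplication, and the Hodge conjecture for it is the main result of the recent
preprint~\cite{OA}. The examples below show how differently the non-algebraic $A_S$ behave.

\section{Examples and remarks}\label{sec:examples}

The torus $A_S$ is simple when the Galois conjugates of $S$ separate the points of $\Sigma$, since the weights of $G$
are then distinct and conjugate. The space $\NS(A_S)\otimes\C$ has a basis indexed by those pairs in $\Sigma$ whose Galois
orbit contains no pair inside $S$~\cite[Prop.~6.1]{Oe}.

\begin{example}[the known cases]
A very general torus has $\fg=\mathfrak{sl}(2n,\R)$, and a very general torus in Voisin's family has
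$\fg=\mathfrak{sl}(4,\C)$. For $n\ge3$ neither is a sum of real orthogonal algebras. So these tori are elementary, and we
recover the two results of~\cite{Vo} quoted in the introduction.
\end{example}

\begin{example}[a positive class]
Let $K=K_0(\theta)$, where $K_0=\Q(\cos\frac{2\pi}7)$ and $\theta^4+\theta+1=0$. The Galois group is $S_4\times\Z/3$,
acting on $\Sigma=\{1,2,3,4\}\times\Z/3$, and complex conjugation is $(12)(34)$. Take
\[
  S=\bigl(\{1,3\}\times\{0,1\}\bigr)\cup\bigl(\{1,4\}\times\{2\}\bigr).
\]
The only nontrivial invariant partitions of $\Sigma$ are the rows and the columns, and $S$ is a union of neither. So
$A_S$ is simple, of dimension $6$. Each of the three orbits of pairs contains a pair inside $S$, so $\NS(A_S)=0$. By
Corollary~\ref{cor:main}, $\An(A_S)=H^0\oplus H^{12}$.

The real places of $K_0$ split $V$ into three complex planes. If $\Phi$ is an alternating $K_0$-multilinear four-form on
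$K$, then $\operatorname{Tr}_{K_0/\Q}\circ\Phi$ is a rational form and a real combination of the volume forms of these
planes. So it is a Hodge class. After multiplying $\Phi$ by a suitable element of $K_0$, all three coefficients are
positive. This class is strongly positive, and its product with $\omega^4$ is positive for every K\"ahler class $\omega$.
Still it is not a combination of Chern classes of sheaves. Positivity therefore does not repair the K\"ahler form of the
Hodge conjecture.
\end{example}

\begin{example}[a face of the cube]
Let $r_1,r_2,r_3$ be square roots of the three roots of $t^3-3t+1$, with $r_1$ imaginary, and let $K=\Q(r_1+r_2+r_3)$.
This is the field of~\cite[Example~13.4]{Oe}. Its embeddings are the vertices $\pm r_1\pm r_2\pm r_3$ of a cube, and the
Galois group is generated by the sign changes and a cyclic shift. Let $S$ be the face on which $r_1$ has the plus sign.
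The six faces separate the vertices, so $A_S$ is simple, of dimension $4$. The reflex field $\Q(r_1)$ has four real
embeddings. So $A_S$ is elementary by Theorem~\ref{thm:reflex}, although its dimension is a power of two.

Its N\'eron--Severi group has rank $4$ and corresponds to the long diagonals. Each of the two inscribed tetrahedra meets
$S$ in two vertices, so together they give a plane of Hodge classes of degree $4$. A tetrahedron is not a union of long
diagonals. Hence no nonzero class of this plane lies in $\An(A_S)$.
\end{example}

\begin{remark}[the choice of metric]
The adapted metric of Section~\ref{sec:classes} is essential. Let $X$ be elementary, and let $L$ be a line bundle whose
Hermitian form is nondegenerate with exactly one negative eigenvalue. Then $H^1(X,L)\ne0$, so there is a non-split
extension $0\to\cO\to E\to L^{-1}\to0$. Its only subsheaf of rank one with torsion-free quotient is $\cO$. So $E$ is stable
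for every K\"ahler class that gives $L$ negative degree, and it is not projectively flat.
\end{remark}

\begin{remark}[the exceptions]\label{rem:exceptions}
Case (b) of Theorem~\ref{thm:main} cannot be dropped. It contains every simple non-algebraic torus of dimension $2$, and
these have the resolution property~\cite{Sc}. It also contains the very general member of Markman's family of
four-dimensional tori~\cite[\S1.4]{Mk}, whose Hodge group is a form of $\mathrm{Spin}(3,4)$. There $\NS=0$, but the
invariant Cayley class lies in $\An(X)$, so the torus is not elementary. We do not know whether every non-algebraic torus
of spin type carries a sheaf that is stable for an adapted metric and not projectively flat. For simple tori this question
arises only in dimensions that are powers of two.
\end{remark}

\begin{thebibliography}{KSV}
\bibitem[AH]{AH} M.~F. Atiyah and F.~Hirzebruch, \emph{The Riemann--Roch theorem for analytic embeddings}, Topology 1
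(1962), 151--166.
\bibitem[BS]{BS} S.~Bando and Y.-T. Siu, \emph{Stable sheaves and Einstein--Hermitian metrics}, in: Geometry and Analysis
on Complex Manifolds, World Scientific, 1994, 39--50.
\bibitem[BaS]{BaS} C.~B\u anic\u a and O.~St\u an\u a\c sil\u a, \emph{Algebraic Methods in the Global Theory of Complex
Spaces}, Wiley, 1976.
\bibitem[BGS]{BGS} E.~Bayer-Fluckiger, B.~van Geemen and M.~Sch\"utt, \emph{Non-projective K3 surfaces with real or Salem
multiplication}, arXiv:2511.19970.
\bibitem[EF]{EF} G.~Elencwajg and O.~Forster, \emph{Vector bundles on manifolds without divisors and a theorem on
deformations}, Ann. Inst. Fourier 32 (1982), no.~4, 25--51.
\bibitem[KSV]{KSV} N.~Kurnosov, A.~Soldatenkov and M.~Verbitsky, \emph{Kuga--Satake construction and cohomology of
hyperk\"ahler manifolds}, arXiv:1703.07477.
\bibitem[Mk]{Mk} E.~Markman, \emph{The monodromy of generalized Kummer varieties and algebraic cycles on their
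intermediate Jacobians}, arXiv:1805.11574.
\bibitem[Me]{Me} S.~Meinhardt, \emph{Stability conditions on generic complex tori}, arXiv:0708.3053.
\bibitem[Mor]{Mor} C.~B. Morrey, \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of
partial differential equations.~I}, Amer. J. Math. 80 (1958), 198--218.
\bibitem[Mo]{Mo} G.~D. Mostow, \emph{Self-adjoint groups}, Ann. of Math. 62 (1955), 44--55.
\bibitem[Mu]{Mu} V.~Mu\~noz, \emph{Spin(7)-instantons, stable bundles and the Bogomolov inequality for complex 4-tori},
arXiv:1302.2846.
\bibitem[Oe]{Oe} K.~Oeljeklaus, \emph{Quasi-abelian Cousin groups of number fields: a Galois-orbit criterion and the
complete list}, arXiv:2611.30386.
\bibitem[OA]{OA} OpenAI, \emph{The rational Hodge conjecture for CM abelian varieties}, preprint, 2026,
github.com/openai/math.
\bibitem[Sc]{Sc} H.-W. Schuster, \emph{Locally free resolutions of coherent sheaves on surfaces}, J. Reine Angew. Math.
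337 (1982), 159--165.
\bibitem[SV]{SV} A.~Soldatenkov and M.~Verbitsky, \emph{$k$-symplectic structures and absolutely trianalytic subvarieties
in hyperk\"ahler manifolds}, arXiv:1409.1100.
\bibitem[Ue]{Ue} K.~Ueno, \emph{Classification Theory of Algebraic Varieties and Compact Complex Spaces}, Lecture Notes in
Math. 439, Springer, 1975.
\bibitem[Ve1]{Ve1} M.~Verbitsky, \emph{Hyperholomorphic bundles over a hyperk\"ahler manifold}, J. Algebraic Geom. 5
(1996), 633--669.
\bibitem[Ve2]{Ve2} M.~Verbitsky, \emph{Coherent sheaves on generic compact tori}, arXiv:math/0310329.
\bibitem[Vo]{Vo} C.~Voisin, \emph{A counterexample to the Hodge conjecture extended to K\"ahler varieties}, Int. Math. Res.
Not. 2002, no.~20, 1057--1075.
\end{thebibliography}

\end{document}
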